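\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\kk}{\mathbf k}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\Int}{int}

\title[Small exotic $\R^4$'s covering closed manifolds]
{Infinitely many small exotic $\R^4$'s cover smoothings of one closed aspherical 4-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a closed aspherical topological 4-manifold, orientable or nonorientable as desired, with infinitely many smooth structures whose universal covers are pairwise nondiffeomorphic. One of the covers is the standard $\R^4$, and the others are small exotic $\R^4$'s. The smooth structures remain distinct after connected sum with arbitrary homotopy spheres. We also realize infinitely many small exotic $\R^4$'s as leaves of smooth codimension-one foliations of closed 5-manifolds. The covers are distinguished by the degree of the monopole map, taken along an exhaustion and reduced modulo primes.
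\end{abstract}

\maketitle

\section{Introduction}

An \emph{exotic $\R^4$} is a smooth manifold homeomorphic but not diffeomorphic to $\R^4$. As in \cite{G3}, it is \emph{small} if each compact subset embeds smoothly in the standard $\R^4$, and \emph{large} otherwise. We answer three questions affirmatively.

\begin{itemize}
\item[(Q1)] Can a closed aspherical 4-manifold have infinitely many smooth structures? Can a closed nonorientable 4-manifold?
\item[(Q2)] Can an exotic $\R^4$, in particular a small one, cover a closed smooth manifold?
\item[(Q3)] Can an exotic $\R^4$ be a leaf of a foliation of a compact manifold?
\end{itemize}

\subsection*{Previous results}
Davis, Hayden, Huang, Ruberman and Sunukjian \cite{DHHRS} constructed exotic pairs of closed aspherical 4-manifolds. They conjecture that the universal covers of their examples are not homeomorphic to $\R^4$, and leave open whether those covers are diffeomorphic to each other \cite[Remark 4.3]{DHHRS}. For each $N$, Baykur \cite{Bay} constructed orientable and nonorientable closed aspherical 4-manifolds with at least $N$ smooth structures. His manifolds depend on $N$. He explains why the minimal genus argument of both papers cannot give an infinite family, and poses the nonorientable case of (Q1) as \cite[Question 7]{Bay}.

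Taylor \cite{Tay} showed that many exotic $\R^4$'s cover no compact manifold. Meni\~no Cot\'on and Schweitzer \cite{MS} showed that many are not leaves of $C^2$ codimension-one foliations of compact manifolds. They state (Q3) as an open problem and record a folklore conjecture that the answer is no.

Very recently exotic 4-spheres, indeed infinitely many, have been announced \cite{O1,O2}. Conditionally on \cite{O1}, Verjovsky \cite{V} observes that the connected sum of $T^4$ with such a sphere is covered by a \emph{large} exotic $\R^4$, which is also a leaf of a solenoid. Connected sums with exotic spheres may well give infinite families as in (Q1) too. Our results do not depend on these announcements. They also cannot be obtained by summing with homotopy spheres, as part (3) of Theorem \ref{A} shows.

\subsection*{New results}

\begin{mainthm}\label{A}
There are closed connected aspherical smooth 4-manifolds $M_0,M_1,M_2,\dots$, all homeomorphic to each other, with the following properties.
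\begin{enumerate}
\item The universal cover $\wt M_0$ is diffeomorphic to $\R^4$.
\item For $k\ge1$, the universal cover $\wt M_k$ is a small exotic $\R^4$.
\item Suppose that some prime divides exactly one of $k$ and $l$. Then $\wt M_k$ and $\wt M_l$ are not diffeomorphic. More generally, for any smooth homotopy 4-spheres $S$ and $S'$, the universal covers of $M_k\#S$ and $M_l\#S'$ are not diffeomorphic.
\end{enumerate}
The $M_k$ can be taken to be all orientable, or all nonorientable.
\end{mainthm}

Letting $k$ run through the primes, we get infinitely many smooth structures on one closed aspherical 4-manifold. They stay distinct in every covering space and modulo homotopy spheres. This answers (Q1) and (Q2). The next theorem answers (Q3).

\begin{mainthm}\label{B}
Infinitely many pairwise nondiffeomorphic small exotic $\R^4$'s occur as leaves of $C^\infty$ codimension-one foliations of closed 5-manifolds. In each of these foliations one leaf is compact, and all other leaves are diffeomorphic to the given exotic $\R^4$.
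\end{mainthm}

\subsection*{Method}
Kato \cite{Kato} studies a closed 4-manifold through the degree of the monopole map on its universal cover. That map need not be proper. He therefore controls it on each compact piece of an exhaustion and passes to a limit. Under spectral hypotheses this gives a degree in $K$-theory.

We also work with an exhaustion, but we obtain properness by embedding each compact piece of the cover in a closed manifold. So we need neither the spectral hypotheses nor the analytic theorems of \cite{Kato}. The resulting degrees depend on the embeddings and need not converge: for $\wt M_k$ they are the powers $k^n$. However, their behaviour modulo a prime $p$ gives a diffeomorphism invariant of the cover, which we call \emph{$p$-tameness}. We show that $\wt M_k$ is $p$-tame if and only if $p$ divides $k$.

Several ideas are borrowed. Detecting an exotic $\R^4$ through embeddings in closed manifolds goes back to Casson \cite{Ca}; see also \cite[\S2]{G3} and \cite{Ga}. Our building block is a ribbon disc exterior together with a kinky handle, as in the ribbon $\R^4$'s of \cite{DF,BG}. The torus twist that we apply to it is modelled on Gompf's infinite order corks \cite{G2}, and we compute its effect as in \cite{FPS}. We pass to closed manifolds by the reflection trick \cite{Da}, absorbing unwanted chambers into balls as in \cite{DHHRS}. The new ingredients are the gluing of the block to itself, which makes the universal cover an $\R^4$, and the use of divisibility.

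\subsection*{Conventions}
Manifolds and embeddings are smooth unless stated otherwise, and corners are smoothed. We write $S^1=\R/\Z$. A framing of a curve in the boundary of an oriented 4-manifold is specified by one nowhere zero normal vector field. We write $h_\kappa$ for a 2-handle attached along a framed curve $\kappa$.

We say that $(B,\kappa)$ \emph{is a 2-handle} if $B\cong B^4$ and $\kappa\subset\partial B$ is a $0$-framed unknot. Gluing such a $B$ to another manifold along a neighbourhood of $\kappa$, respecting framings, is the same as attaching a 2-handle.

\section{The degree of a closed 4-manifold}

Call a 4-manifold $Z$ \emph{admissible} if it is closed, connected and oriented, with $b^+(Z)\ge2$. If a spin$^c$ structure $\mathfrak s$ has expected dimension zero, the Seiberg--Witten invariant $\SW_Z(\mathfrak s)$ is the signed count of monopoles, that is, the degree of the monopole map. Define
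\[
\deg Z=\gcd\{\SW_Z(\mathfrak s):\ \mathfrak s\text{ has expected dimension }0\}\ \ge 0 .
\]
Here $\deg Z=0$ if there is no nonzero invariant in this set. We use four standard facts.

\begin{itemize}
\item[(S1)] If an admissible $Z$ is symplectic, then $\deg Z=1$ \cite{Tau}.
\item[(S2)] If an admissible $Z$ contains an embedded 2-sphere of square zero whose homology class has infinite order, then $\deg Z=0$ \cite{FS}.
\item[(S3)] Connected sum with an integral homology 4-sphere does not change the Seiberg--Witten invariants of an admissible manifold \cite{KMT,Bau}. So it does not change the degree.
\item[(S4)] Let $Y$ be compact, connected and oriented, with $\partial Y=T^3$ and $b^+(Y)\ge2$. For primitive $v\in H_1(\partial Y)$, let $Y(v)=Y\cup (T^2\times D^2)$, where $\partial D^2$ is glued to $v$. Fix a spin$^c$ structure on $Y$ with $c_1|_{\partial Y}=0$. With suitable homology orientations, the sum of $\SW_{Y(v)}$ over its extensions of expected dimension zero is a linear function of $v$ \cite{MMS}.
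\end{itemize}

\begin{lem}\label{twist}
Let $Y$ be compact, connected and oriented with boundary $T^3$. Let $m,\lambda$ be part of a basis of $H_1(\partial Y)$, and put $Z_k=Y(m+k\lambda)$. Suppose that the core torus is null-homologous in every $Z_k$, and that one $Z_k$ is admissible. Then all $Z_k$ are admissible, and:
\begin{enumerate}
\item if a prime $p$ divides $k$, then $p\mid\deg Z_k$ if and only if $p\mid\deg Z_0$;
\item if $\deg Z_0=0$, then $\deg Z_k=|k|\deg Z_1$.
\end{enumerate}
\end{lem}

\begin{proof}
Because the core torus is null-homologous, $H_2(Y)\to H_2(Z_k)$ is onto and $H^2(Z_k)\to H^2(Y)$ is injective. The first fact gives $b^+(Z_k)=b^+(Y)$.

Every class in $H^2(Z_k)$ vanishes on the core torus, and hence restricts to zero on $\partial Y$. So restriction identifies the spin$^c$ structures on $Z_k$ with the spin$^c$ structures $\mathfrak s$ on $Y$ satisfying $c_1(\mathfrak s)|_{\partial Y}=0$. The expected dimension does not depend on $k$, since $c_1^2$, the Euler characteristic and the signature can all be computed on $Y$.

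The sum in (S4) for $Z_k$ therefore has a single term. Thus, for each $\mathfrak s$ of expected dimension zero, $\SW_{Z_k}(\mathfrak s)=\pm(a_{\mathfrak s}+kb_{\mathfrak s})$ with integers $a_{\mathfrak s},b_{\mathfrak s}$ independent of $k$. Both claims follow.
\end{proof}

\section{The building block}\label{block}

We construct compact oriented 4-manifolds $K_k\subset A_k$ and $X_k$, for $k\in\Z$. A few signs are immaterial in this section: two surgery coefficients, one framing, and the directions in which circles are matched. They will be fixed, independently of $k$, in the proof of Proposition \ref{embed}.

\subsection{A twisted ribbon disc exterior}
Fix $\varepsilon=1/100$. Let $\Sigma$ be the torus with coordinates $(y,z)$, with the open disc $y^2+z^2<\varepsilon^2$ removed. It contains two circles, an arc and a boundary point:
\[
\alpha=\{y=\tfrac12\},\qquad \beta=\{z=\tfrac12\},\qquad \delta=\{z=0\},\qquad q=(0,-\varepsilon).
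\]
In the torus $S^1_x\times\partial\Sigma$, let $m$ and $\lambda$ be the classes of the first and second factors. Let $V_k$ be the solid torus with this boundary and with meridian $m+k\lambda$.

Let $P$ be obtained from $S^1_\theta\times\Sigma$ by Dehn surgery on $\{\frac13\}\times\alpha$ and $\{\frac23\}\times\beta$, each with coefficient $\pm1$ relative to the framing given by $\Sigma$. Then $P$ is the mapping torus of a product $\tau_\beta^{\pm1}\tau_\alpha^{\pm1}$ of Dehn twists. Filling $\partial P=S^1_\theta\times\partial\Sigma$ along the $\theta$-circle gives the open book obtained by plumbing two Hopf bands with cores $\alpha$ and $\beta$. So $P$ is a knot exterior in $S^3$, the $\theta$-circles in $\partial P$ are meridians, and $\{0\}\times\beta$ is unknotted in $S^3$.

Let $J\subset S^1_x$ be a very short closed arc centred at $0$, and let $J^c$ be the closure of its complement. Define
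\[
K_k=(J\times P)\ \cup_{J\times S^1_\theta\times\partial\Sigma}\ (S^1_\theta\times V_k).
\]
The boundary $(\partial J\times P)\cup(J^c\times S^1_\theta\times\partial\Sigma)$ does not depend on $k$. It contains two disjoint framed curves:
\begin{itemize}
\item $\mu=\{x=\frac56\}\times S^1_\theta\times\{q\}$, framed by any $S^1_\theta$-invariant normal field (all such fields are homotopic);
\item $\gamma=\partial\,(J^c\times\{\theta=0\}\times\delta)$, framed by $\partial_\theta$.
\end{itemize}

\begin{lem}\label{K}
\begin{enumerate}
\item $K_k\cong J\times P$, and $(K_k\cup h_\mu,\gamma)$ is a 2-handle.
\item In $K_0$, the curve $\gamma$ bounds a properly embedded disc over which its framing extends.
\end{enumerate}
\end{lem}

\begin{proof}
The meridian $m+k\lambda$ meets $\lambda$ once. Hence the annulus $J\times\partial\Sigma$ is longitudinal in $V_k$, and $V_k\cong (J\times\partial\Sigma)\times[0,1]$ is a collar on it. This identifies $K_k$ with $J\times P^+$, where $P^+$ is $P$ with an exterior collar.

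The identification is $S^1_\theta$-equivariant on the collar. We may therefore take $\mu$ to be the meridian at $q$ in $\{0\}\times\partial P^+$, framed by the $J$-direction. Attaching a 3-dimensional 2-handle to $P^+$ along this meridian gives a 3-ball $B^3$. So $K_k\cup h_\mu\cong J\times B^3$.

For $k=0$ we have $V_0=D^2\times\partial\Sigma$ with $\partial D^2=S^1_x$. We can take the collar structure to come from an identification $D^2\cong J\times[0,1]$. Then $\gamma=\partial(J\times\delta^+)$, where $\delta^+$ is the arc $\{0\}\times\delta$ extended through the collar. The field $\partial_\theta$ is normal to the disc $J\times\delta^+$. This proves (2).

Close up $\delta^+$ along the arc of the binding that avoids $q$. The result is isotopic in the page to $\{0\}\times\beta$, so it is unknotted. Thus $\delta^+$ is a trivial arc in $B^3$, the disc $J\times\delta^+$ is standard in $J\times B^3$, and $\gamma$ is a $0$-framed unknot. This last assertion involves only the framed link $\mu\cup\gamma$ in $\partial K_0=\partial K_k$, so it holds for every $k$.
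\end{proof}

\begin{cor}\label{replace}
Let a compact oriented 4-manifold contain a copy of $K_l$ in its interior, with either orientation. Replacing $K_l$ by $K_k$ changes neither $H_1$ nor the Euler characteristic. If the manifold is admissible, Lemma \ref{twist} applies to the resulting family.
\end{cor}

\begin{proof}
Let $Y$ be the complement of the interior of $S^1_\theta\times V_l$. The manifolds in question are the fillings of this $T^3$ boundary along $m+k\lambda$. The class $\lambda$ vanishes in $H_1(Y)$, because it bounds a page of $P$. So $H_1(Y)/(m+k\lambda)$ does not depend on $k$. Neither does the Euler characteristic. The core torus lies in $K_k$, and $H_2(K_k)\cong H_2(P)=0$.
\end{proof}

\subsection{A kinky handle}
Let $\Sigma'$ be another punctured torus, with simple closed curves $\alpha',\beta'$ meeting transversely in one point. Put $I=[-1,1]$ and $Q=\Sigma'\times I$. Frame curves in $\partial Q\times\{0\}\subset\partial(Q\times I)$ by the last coordinate direction.

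Let $G$ be $Q\times I$ with a 2-handle attached along $\alpha'\times\{1\}\times\{0\}$, with framing $\pm1$ relative to this one. Its boundary contains the framed curves
\[
\mu'=\partial\Sigma'\times\{0\}\times\{0\},\qquad \omega=\beta'\times\{-1\}\times\{0\}.
\]

\begin{lem}\label{G}
The inclusion $\omega\subset G$ is a homotopy equivalence, $\mu'$ is null-homotopic in $G$, and $(G\cup h_\omega,\mu')$ is a 2-handle.
\end{lem}

\begin{proof}
The first two claims hold because $G\simeq\Sigma'\cup_{\alpha'}D^2$ and $\mu'$ represents the commutator of $\alpha'$ and $\beta'$.

Let $Q'$ be $Q$ with a 3-dimensional 2-handle attached along $\beta'\times\{-1\}$. Then $Q'$ is a solid torus, $\alpha'\times\{1\}$ is a longitude of it, and $(Q\times I)\cup h_\omega=Q'\times I$. The 2-handle of $G$ cancels the 1-handle of $Q'\times I$, so $G\cup h_\omega\cong B^4$.

Compressing $\Sigma'\times\{-1\}$ along $\beta'$ shows that $\mu'$ bounds a disc in $\partial Q'\times\{0\}$ disjoint from $\alpha'\times\{1\}\times\{0\}$. This disc lies in the boundary of the 4-ball, and the last coordinate direction is normal to it. So $\mu'$ is a $0$-framed unknot.
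\end{proof}

\subsection{Blocks and chains}
Let $A_k=K_k\cup G$, where tubular neighbourhoods of $\mu$ and $\mu'$ in the two boundaries are identified, respecting framings. We call $\gamma$ the \emph{input} and $\omega$ the \emph{output} of $A_k$. The boundary of $A_k$, with these two framed curves, does not depend on $k$.

\begin{lem}\label{Ablock}
\begin{enumerate}
\item $(A_k\cup h_\omega,\gamma)$ is a 2-handle.
\item The inclusion $\omega\subset A_k$ is a homotopy equivalence, and $\gamma$ is null-homotopic in $A_k$.
\item The identity of the boundary extends to a homeomorphism $A_k\to A_0$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{G}, $A_k\cup h_\omega\cong K_k\cup h_\mu$. So (1) follows from Lemma \ref{K}.

Since $\mu'$ is null-homotopic in $G$, we have $A_k\simeq G\vee(K_k\cup_\mu D^2)$. The second summand is contractible by Lemma \ref{K}, and it contains $\gamma$. This proves (2).

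For (3) we use the following case of Conway and Powell's classification \cite[Theorem 1.10]{CP}. Let $A,A'$ be compact oriented 4-manifolds homotopy equivalent to $S^1$, with connected boundaries whose fundamental groups map onto $\Z$. Then any orientation-preserving homeomorphism $\partial A\to\partial A'$ compatible with the maps to $\Z$ extends to a homeomorphism $A\to A'$.

The other hypotheses of that theorem are automatic in this case. Indeed, $A$ is spin, and with coefficients in $\Lambda=\Z[t^{\pm1}]$ we have
\[
H_1(A;\Lambda)=H_2(A;\Lambda)=0,\qquad H_2(A,\partial A;\Lambda)\cong H^2(A;\Lambda)=0 .
\]
Hence $H_1(\partial A;\Lambda)=0$, and the intersection and Blanchfield forms both vanish.

In our situation $\partial A_k$ is connected, since $H_1(A_k,\partial A_k)\cong H^3(A_k)=0$. It contains the generator $\omega$ of $\pi_1(A_k)$. Since $H_2(A_k,\partial A_k)\cong H^2(A_k)=0$, the map $H_1(\partial A_k)\to H_1(A_k)=\Z[\omega]$ is an isomorphism. So the map from the boundary group to $\Z$ does not depend on $k$, and the theorem applies.
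\end{proof}

Shrink $K_k$ by deleting a boundary collar. This gives a copy of $K_k$ in $\Int A_k$, outside which all the $A_k$ are identified. Let the \emph{core} $C_k\subset\Int A_k$ be the complement of a thinner open collar of $\partial A_k$, so that $C_k$ contains this copy of $K_k$. Apply Lemma \ref{Ablock}(3) to the cores and extend by the identity. This gives a homeomorphism
\begin{equation}\label{phi}
\phi_k\colon A_k\to A_0\quad\text{that is the identity outside }C_k .
\end{equation}

A \emph{chain} is a sequence of blocks in which a tubular neighbourhood of each output is glued to one of the next input, respecting framings and the orientations of the blocks. Let $X_k$ be obtained from a single $A_k$ by gluing its output to its own input in the same way.

\begin{lem}\label{X}
\begin{enumerate}
\item Attaching a 2-handle to the last output of a finite chain gives a 4-ball.
\item $X_k\simeq S^1$, its boundary is connected, and its universal cover $\wt X_k$ is the bi-infinite chain of copies of $A_k$.
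\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from Lemma \ref{Ablock}(1) by induction, starting at the last block.

By Lemma \ref{Ablock}(2), $X_k$ is homotopy equivalent to the circle $\omega$ with a cylinder attached, one end along $\omega$ and the other along a constant loop. This space is $(S^1\vee S^1)\cup_\omega D^2\simeq S^1$. The boundary is connected because $H^3(X_k)=0$. The bi-infinite chain is a connected infinite cyclic cover, so it is the universal cover.
\end{proof}

\section{Closing up a finite chain}

Let $n\ge2$ and $\kk=(k_1,\dots,k_n)\in\Z^n$. We construct an admissible manifold $Z(\kk)$ containing a chain, and compute its degree.

\subsection{The manifold $Z(\kk)$}
Let $F_1,\dots,F_n$ be copies of the torus with coordinates $(x,z)$. Form the oriented connected sum $F=F_1\#\cdots\#F_n$ as follows. For $i<n$, remove the $\varepsilon$-discs about $(\frac56,\frac34)\in F_i$ and $(\frac12,\frac34)\in F_{i+1}$, and join the resulting circles by a neck.

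Put $N=F\times S^1_y$. The part of $N$ over $F_i$, which we call \emph{region $i$}, has coordinates $(x,y,z)$. It contains three disjoint circles
\[
a_i=\{x=\tfrac13,\ y=\tfrac12\},\qquad b_i=\{x=\tfrac23,\ z=\tfrac12\},\qquad c_i=\{y=z=0\}.
\]

Choose an area form $\Omega_F$ and a closed 1-form $\xi$ on $F$ that equal $dx\wedge dz$ and $dz$ outside small neighbourhoods of the necks. Such a $\xi$ exists because $dz$ is exact near the removed discs. On $S^1_\theta\times N$ put
\[
\Omega=d\theta\wedge(dy+\xi)+\Omega_F .
\]
This form is closed and $\Omega^2=2\,d\theta\wedge dy\wedge\Omega_F$, so it is symplectic. We use its orientation. The tori $S^1_\theta\times a_i$ and $S^1_\theta\times b_i$ are symplectic.

Let $\mathcal E$ be the rational elliptic surface with an open tubular neighbourhood of a regular fibre removed. It is a Lefschetz fibration over the disc with boundary $T^2\times S^1$. Its twelve vanishing cycles are $u,v,u,v,\dots$, where $u$ and $v$ are the coordinate circles of the fibre \cite[Chapters 7 and 8]{GS}. Consequently:

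\begin{itemize}
\item[$(*)$] Up to three circles, each parallel to $u$ or $v$ and lying in distinct fibres of $\partial\mathcal E$, bound disjoint discs (\emph{thimbles}) in $\mathcal E$. Each thimble has relative normal Euler number $-1$ with respect to the normal field tangent to the fibre.
\end{itemize}

Define $Z(\kk)$ by modifying $S^1_\theta\times N$ in three steps.
\begin{enumerate}
\item Replace the $\varepsilon$-neighbourhood of each $S^1_\theta\times c_i$ by $S^1_\theta\times V_{k_i}$.
\item Replace the $\varepsilon$-neighbourhood of each $S^1_\theta\times a_i$ and each $S^1_\theta\times b_i$ by a copy of $\mathcal E$. Use the fibre sum gluing given by the product framings. Match $u,v$ with the two coordinate circles of the torus, up to signs chosen to respect the symplectic orientations.
\item Blow up $n-1$ points, specified below.
\end{enumerate}
We make the same choices in every region and every neck, and for every $n$ and $\kk$.

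\begin{prop}\label{embed}
The manifold $Z(\kk)$ contains disjoint copies of $K_{k_1},\dots,K_{k_n}$, and changing $k_i$ amounts to replacing the $i$th copy. The first $n-1$ copies extend to an embedded chain $A_{k_1}\cup\dots\cup A_{k_{n-1}}$.
\end{prop}

\begin{proof}
In region $i$, let $r$ be the distance from $(x,y)$ to $(\frac13,\frac12)$. Consider the following subsets. Coordinates that are not mentioned are free.
\[
\begin{array}{ll}
H_i: & x=0,\quad (y,z)\in\Sigma;\\[2pt]
D_i^\alpha: & \theta=\frac13,\quad y=\frac12,\quad 0\le x\le\frac13-\varepsilon;\\[2pt]
D_i^\beta: & \theta=\frac23,\quad z=\frac12,\quad \frac23+\varepsilon\le x\le1;\\[2pt]
R_i: & \theta=0,\quad r=2\varepsilon;\\[2pt]
D_i': & \theta=0,\quad x=\frac13,\quad \frac12+\varepsilon\le y\le\frac12+2\varepsilon;\\[2pt]
\Gamma_i: & \theta=0,\quad z=0,\quad x\in J^c,\quad \varepsilon\le y\le1-\varepsilon,\quad r\ge2\varepsilon .
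\end{array}
\]
Thus $H_i\cong S^1_\theta\times\Sigma$, the set $R_i$ is a torus, and the other four sets are annuli.

For $i<n$ define an arc $\rho_i\subset N$. It starts at $(x,y,z)=(\frac56,0,1-\varepsilon)$ in region $i$ and runs in the direction of decreasing $z$ to the neck. It crosses the neck while $y$ changes from $0$ to $\frac12$. In region $i+1$ it runs along $\{y=\frac12,\ z=\frac34\}$ from $x=\frac12-\varepsilon$ to $x=\frac13+\varepsilon$. Put $\Delta_i=S^1_\theta\times\rho_i$.

Each of the annuli $D_i^\alpha$, $D_i^\beta$, $D_i'$, $\Delta_i$ ends on a coordinate circle in a fibre of a copy of $\partial\mathcal E$. The copy at $b_i$ receives only $D_i^\beta$. The copy at $a_i$ receives $D_i^\alpha$, $D_i'$ and, if $i>1$, $\Delta_{i-1}$, in three different fibres. By $(*)$ we can cap all these annuli with disjoint thimbles. We keep the same names for the resulting discs.

The blow-ups in step (3) are made at one point of the thimble of each $\Delta_i$, and we replace $\Delta_i$ by its proper transform. The discs $D_i^\alpha,D_i^\beta,D_i'$ then have relative Euler number $-1$ with respect to $\partial_\theta$. The disc $\Delta_i$ has relative Euler number $-2$ with respect to the $S^1_\theta$-invariant framing.

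The coordinates show that the only intersections among these sets are the following.
\begin{itemize}
\item $D_i^\alpha$ and $D_i^\beta$ meet $H_i$ in their boundaries $\{\frac13\}\times\alpha$ and $\{\frac23\}\times\beta$.
\item $D_i'$ meets $R_i$ in its boundary $\alpha_i'$, and leaves $R_i$ in the direction $-\partial_r$.
\item $\Gamma_i$ meets $R_i$ in its inner boundary $\beta_i'$, and leaves $R_i$ in the direction $+\partial_r$. The curves $\alpha_i'$ and $\beta_i'$ cross once in $R_i$, and this point is all of $D_i'\cap\Gamma_i$.
\item $\Delta_i$ meets $R_{i+1}$ transversely in one point, which is not on $\alpha'_{i+1}\cup\beta'_{i+1}$.
\end{itemize}
Of these sets, only $H_i$, $\Gamma_i$ and $\Delta_i$ meet $S^1_\theta\times V_{k_i}$, and they do so within their boundaries.

\smallskip
\emph{The copy of $K_{k_i}$.} Thicken $D_i^\alpha$ and $D_i^\beta$ to thin 2-handles $D^2\times D^2$ attached to $H_i$. In $H_i$ replace each $\partial D^2\times D^2$ by $D^2\times\partial D^2$. This performs Dehn surgery with the framings that extend over the discs.

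These framings differ by $\pm1$ from the $\partial_\theta$-framing, which agrees with the framing given by $\Sigma$. So the new hypersurface is a copy of $P$. Give it a thin bicollar $J\times P$ whose $J$-coordinate is $x$ away from the two discs. The union of this bicollar with $S^1_\theta\times V_{k_i}$ is $K_{k_i}$. Its curve $\mu$ is $\partial\Delta_i$, and its curve $\gamma$ is the outer boundary of $\Gamma_i$.

\smallskip
\emph{The copy of $G$.} For $i<n$, orient $\Delta_i$ and $R_{i+1}$ so that they intersect positively, and resolve the intersection point. The result is a punctured torus $\Sigma'$ with boundary $\mu$. It contains $\alpha'=\alpha'_{i+1}$ and $\beta'=\beta'_{i+1}$. Its relative Euler number with respect to the framing of $\mu$ is
\[
\Delta_i^2+2\,\Delta_i\cdot R_{i+1}+R_{i+1}^2=-2+2+0=0 .
\]

Trivialize the normal bundle of $\Sigma'$ near $\alpha'\cup\beta'$ by $(-\partial_r,\partial_\theta)$. Since $\Sigma'$ deformation retracts to $\alpha'\cup\beta'$, the trivialization extends over $\Sigma'$. Since the relative Euler number is zero, it induces the given framing on $\mu$. So a tubular neighbourhood of $\Sigma'$ is a copy of $Q\times I$, attached to $K_{k_i}$ along $\mu$ with the correct framing.

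The disc $D'_{i+1}$ leaves this neighbourhood along $\alpha'\times\{1\}\times\{0\}$. Its thickening is a 2-handle with framing $\pm1$ relative to $\partial_\theta$. This gives $G$, and hence $A_{k_i}$.

\smallskip
\emph{The gluing.} The annulus $\Gamma_{i+1}$ leaves $G$ along $\omega=\beta'\times\{-1\}\times\{0\}$ and ends on the curve $\gamma$ of $K_{k_{i+1}}$. The field $\partial_\theta$ is normal to it and gives the prescribed framing at both ends. For $i<n-1$, its thickening $S^1\times D^2\times[0,1]$ therefore joins the output of $A_{k_i}$ to the input of $A_{k_{i+1}}$ as required.

The signs that occur in this construction do not depend on $i$, $n$ or $\kk$. We take them as the signs left open in Section \ref{block}.
\end{proof}

\begin{prop}\label{degree}
The manifold $Z(\kk)$ is admissible, and $\deg Z(\kk)=|k_1k_2\cdots k_n|$.
\end{prop}

\begin{proof}
In region $i$, choose an arc from the boundary of the $\varepsilon$-neighbourhood of $a_i$ to that of $b_i$. Let its interior avoid the three $\varepsilon$-neighbourhoods and cross $r=2\varepsilon$ once. Multiply it by $S^1_\theta$ and cap both ends with thimbles. The resulting closed surface meets $R_i$ transversely once and misses $R_j$ for $j\ne i$.

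So the disjoint square-zero tori $R_1,\dots,R_n$ span an $n$-dimensional isotropic subspace of $H_2(Z(\kk);\R)$. Hence $b^+\ge n\ge2$, and each $[R_i]$ has infinite order.

Suppose that $k_i=0$. The annulus $\Gamma_i$ together with the disc $J\times\delta^+$ of Lemma \ref{K} is a compressing disc for $R_i$. Both it and $R_i$ lie in the hypersurface $\theta=0$. Compressing $R_i$ inside this hypersurface gives an embedded sphere of square zero homologous to $R_i$. By (S2),
\begin{equation}\label{zero}
\deg Z(\kk)=0\quad\text{whenever some }k_i=0 .
\end{equation}

Next let $\kk=(1,\dots,1)$. Near $S^1_\theta\times c_i$ we have $\Omega=d\theta\wedge d(y+z)+dx\wedge dz$. So this torus and its parallel copies $\{y,z\text{ constant}\}$ are Lagrangian. Its meridian is $\lambda$, and $m$ is the Lagrangian push-off of the $x$-circle.

Filling along $\lambda+m$ is therefore a Luttinger surgery. It gives a symplectic manifold and leaves the form unchanged away from the torus \cite{ADK}. Step (2) consists of symplectic sums \cite{G1}, and step (3) of blow-ups. So $Z(1,\dots,1)$ is symplectic, and it has degree $1$ by (S1).

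By \eqref{zero} and Corollary \ref{replace}, Lemma \ref{twist}(2) applies to each coordinate of $\kk$ in turn. This gives the formula.
\end{proof}

\section{The closed manifolds and their universal covers}

We recall the reflection construction \cite{Da}, following \cite[\S3]{DHHRS}. Fix a smooth flag triangulation of the common boundary of the $X_k$, with vertex set $\mathcal V$. Let $W$ be the associated right-angled Coxeter group. Gluing copies of $X_k$ (\emph{chambers}) along the 3-cells dual to the vertices gives a connected oriented smooth manifold
\[
\mathcal D_k=(W\times X_k)/\!\sim .
\]
The group $W$ acts on it smoothly, properly and cocompactly, and the generators reverse orientation. Each point stabilizer is conjugate to a subgroup generated by the vertices of a simplex.

We use the following fact \cite[Lemmas 3.1 and 3.2]{DHHRS}.
\begin{itemize}
\item[(D)] The chambers can be ordered so that each meets the union of its predecessors in a PL 3-ball in the boundary. The union $\Pi_j$ of the first $j$ chambers is therefore PL homeomorphic to a boundary sum of $j$ copies of $\pm X_k$. Every compact subset of $\mathcal D_k$ lies in the interior of some $\Pi_j$.
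\end{itemize}

The homeomorphism in (D) is built from isotopies supported in boundary collars, so it can be taken to be the identity near the core $C_k$ of the first chamber. The summing balls can be placed anywhere in the connected boundary $\partial X_k$. We place them away from the solid torus along which $A_k$ was glued to itself.

In dimension four, a PL homeomorphism can be replaced by a diffeomorphism, relative to a compact set near which it is already one \cite{Mu,Ce,HM}. So $\Int\Pi_j$ is diffeomorphic to the interior of the boundary sum, by the identity near $C_k$.

Let $\pi\colon W\to(\Z/2)^{\mathcal V}$ be the abelianization. For orientable examples put $W_0=\ker\pi$. For nonorientable examples, following \cite[Lemma 3]{Bay}, put $W_0=\pi^{-1}\{0,e\}$, where $e$ is a sum of five distinct basis vectors.

A nontrivial element of a point stabilizer maps to a nonzero vector with at most four nonzero coordinates. So $W_0$ acts freely in both cases. It preserves orientation in the first case and does not in the second. Define the closed smooth manifold
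\[
M_k=\mathcal D_k/W_0 .
\]
Applying \eqref{phi} in each chamber gives a homeomorphism $M_k\to M_0$. We also put
\[
L_k=\Int\wt X_k .
\]

\begin{prop}\label{cover}
Let $U_k$ denote $\wt M_k$ for all $k$, or $L_k$ for all $k$.
\begin{enumerate}
\item $U_k$ is homeomorphic to $U_0$. It is obtained from $U_0$ by replacing a locally finite family of disjoint copies of $K_0$, one in each lifted core, by copies of $K_k$.
\item There is a lifted core $C_k\subset U_k$ with the following property. Every relatively compact open set $O\supset C_k$ embeds in a finite chain of copies of $A_k$. Near $C_k$, the embedding is the given identification with the core of one block.
\item Every compact subset of $U_k$ embeds smoothly in $\R^4$.
\item $U_0$ is diffeomorphic to $\R^4$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{X}(2), the core lifts to $\wt X_0$, and hence to $U_0$. Replace $K_0$ by $K_k$ in every lifted core. This gives a covering space of $M_k$, or of $\Int X_k$. By \eqref{phi} it is homeomorphic to $U_0$, so it is the universal cover. This proves (1).

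For the other parts let $U_k=\wt M_k=\wt{\mathcal D}_k$. The proof for $L_k$ is the same, with the tree below reduced to one vertex.

Fix a lift $C_k$ of the core of the first chamber. Enlarge $O$ so that it is connected. The image of $\overline O$ in $\mathcal D_k$ lies in some $\Int\Pi_j$. By (D) and van Kampen's theorem, $\pi_1(\Pi_j)\to\pi_1(\mathcal D_k)$ is injective. So $\overline O$ lies in a copy of the universal cover of $\Int\Pi_j$. That cover is the interior of a union of copies of $\pm\wt X_k$, glued along disjoint boundary 3-balls in the pattern of a tree.

By compactness, $\overline O$ lies in the interior of a compact submanifold $Y$ of the following form. It consists of finitely many finite chains, at most one in each copy of $\wt X_k$, glued along boundary 3-balls in the pattern of a finite tree. These 3-balls miss the inputs and outputs. One of the chains, the \emph{base chain}, contains $C_k$.

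Attach a 2-handle to the last output of every chain other than the base chain. By Lemma \ref{X}(1), each of these chains becomes a 4-ball. Thus $Y$ embeds in a boundary sum of the base chain with 4-balls. That sum is diffeomorphic to the base chain, by the identity near $C_k$. This proves (2). Attaching a 2-handle to the base chain as well gives a 4-ball containing $Y$, which proves (3).

If $k=0$, each of these 2-handles can be found in the next block of the same copy of $\wt X_0$, by Lemma \ref{K}(2). So every compact subset of $U_0$ lies in the interior of a smoothly embedded closed 4-ball. By the disc theorem \cite{Pa}, the region between two strictly nested smooth closed 4-balls is $S^3\times[0,1]$. Hence $U_0\cong B^4\cup (S^3\times[0,\infty))\cong\R^4$.
\end{proof}

\section{The degree modulo $p$ along an exhaustion}

Let $U$ be a smooth open 4-manifold, and let $C\subset U$ be compact. A \emph{resmoothing supported in $C$} is a smooth structure on the topological manifold $U$ that agrees with the given one on $U\setminus C$. If an open set $O\supset C$ is smoothly embedded in an admissible manifold $Z$, such a resmoothing turns $Z$ into another admissible manifold $Z'$.

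\begin{defn}
Let $p$ be a prime. We say that $U$ is \emph{$p$-tame} if every compact $C\subset U$ lies in a relatively compact open set $O$ with the following property. For every smooth embedding of $O$ in an admissible $Z$, and every resmoothing supported in $C$,
\[
p\mid\deg Z\iff p\mid\deg Z' .
\]
\end{defn}

No orientation condition is imposed on the embedding. So $p$-tameness is invariant under all diffeomorphisms of $U$.

\begin{prop}\label{tame}
Let $U_k$ be as in Proposition \ref{cover}. Let $U$ be obtained from $U_k$ by connected sums with homotopy 4-spheres, along a locally finite family of disjoint balls that miss the lifted cores. The family may be empty. Then $U$ is $p$-tame if and only if $p\mid k$.
\end{prop}

\begin{proof}
\emph{Suppose that $p\nmid k$.} Let $C$ be the core of Proposition \ref{cover}(2). Pulling back the smooth structure of $A_0$ by \eqref{phi} gives a resmoothing supported in $C$.

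Let $O\supset C$ be any relatively compact open subset of $U$. It meets only finitely many of the homotopy sphere summands. By Propositions \ref{cover}(2) and \ref{embed}, it embeds in
\[
Z=Z(k,\dots,k)\#S
\]
for some $n$ and some homotopy sphere $S$, with $C$ going to the core of one block. The resmoothing changes that block to $A_0$, so
\[
Z'\cong Z(k,\dots,k,0,k,\dots,k)\#S .
\]
By Proposition \ref{degree} and (S3), $\deg Z=|k|^n$ and $\deg Z'=0$. The prime $p$ divides the second number and not the first. Since $O$ was arbitrary, $U$ is not $p$-tame.

\smallskip
\emph{Suppose that $p\mid k$.} Let $K_k^j$ be the copies of $K_k$ in $U$ given by Proposition \ref{cover}(1). Replacing each of them by a copy $K_0^j$ of $K_0$ gives a manifold $U^0$. Let $\mathcal X$ be the complement of the interiors of these copies; it is a closed subset of both $U$ and $U^0$.

By Proposition \ref{cover}(4), $U^0$ is $\R^4$ summed with a locally finite family of homotopy spheres. So every compact subset of $U^0$ lies in the interior of a compact contractible smooth submanifold with boundary $S^3$. To find one, take a large ball in $\R^4$ and isotope its boundary off the summing balls.

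Let $C\subset U$ be compact, and let $\mathcal I$ be the finite set of $j$ for which $K_k^j$ meets $C$. Choose such a contractible submanifold $B\subset U^0$ with
\[
(C\cap\mathcal X)\cup\bigcup_{j\in\mathcal I}K_0^j\ \subset\ \Int B .
\]
Let $\mathcal J$ be the finite set of $j\notin\mathcal I$ for which $K_0^j$ meets $B$. Let $O\subset U$ be a relatively compact open set containing
\[
(B\cap\mathcal X)\cup\bigcup_{j\in\mathcal I\cup\mathcal J}K_k^j .
\]
Then $O\supset C$. Suppose that $O$ is embedded in an admissible $Z$, and that $Z'$ comes from a resmoothing supported in $C$.

For $j\in\mathcal J$, the copy $K_k^j$ misses $C$, so it is a smooth submanifold of both $Z$ and $Z'$. Replace all these copies by $K_0$, obtaining $\widehat Z$ and $\widehat Z'$. Since $p\mid k$, Corollary \ref{replace} and Lemma \ref{twist}(1) give
\begin{equation}\label{undo}
p\mid\deg Z\iff p\mid\deg\widehat Z,\qquad\quad
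p\mid\deg Z'\iff p\mid\deg\widehat Z' .
\end{equation}

Now $\widehat Z$ contains the manifold $\widehat B$ obtained from $B$ by replacing $K_0^j$ by $K_k^j$ for $j\in\mathcal I$. Its boundary is $S^3$, and its interior contains $C$. By Corollary \ref{replace}, $H_1(\widehat B)=0$ and $\chi(\widehat B)=1$. So capping off $\widehat B$ gives an integral homology sphere.

The manifold $\widehat Z'$ differs from $\widehat Z$ only in the smooth structure on the interior of $\widehat B$. Hence $\widehat Z$ and $\widehat Z'$ are connected sums of one and the same admissible manifold with two homology spheres. By (S3), $\deg\widehat Z=\deg\widehat Z'$. Together with \eqref{undo}, this shows that $U$ is $p$-tame.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The manifolds $M_k$ are closed, connected and mutually homeomorphic. They are orientable or not according to the choice of $W_0$. By Proposition \ref{cover}, $\wt M_0\cong\R^4$, and each $\wt M_k$ is homeomorphic to $\R^4$. This proves (1) and asphericity.

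Form $M_k\#S$ along a ball that misses the cores. Its universal cover is a manifold $U$ as in Proposition \ref{tame}. It is therefore $p$-tame exactly for the primes $p$ dividing $k$. This proves (3).

If $k\ge1$, some prime divides $0$ but not $k$. So $\wt M_k$ is not diffeomorphic to $\wt M_0\cong\R^4$. It is small by Proposition \ref{cover}(3). This proves (2).
\end{proof}

\section{Exotic leaves}

\begin{proof}[Proof of Theorem \ref{B}]
By Propositions \ref{cover} and \ref{tame}, the manifolds $L_k=\Int\wt X_k$, for $k$ prime, are pairwise nondiffeomorphic small exotic $\R^4$'s. We realize each as a leaf by the classical device of suspending an irrational rotation and spinning the leaves towards the boundary.

Let $DX_k$ be the double of $X_k$. Choose a smooth function $w\colon DX_k\to\R$ with $0$ a regular value and $w^{-1}(0)=\partial X_k$. Choose a smooth map $f\colon DX_k\to S^1$ that restricts to a homotopy equivalence on each half. On the closed 5-manifold $DX_k\times S^1_t$ put
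\[
\vartheta=w^2\,(dt-\sqrt2\,df)+dw .
\]
Where $w\ne0$ this form has a nonzero $dt$-component, and where $w=0$ it equals $dw\neq0$. So it vanishes nowhere. Where $w\ne0$, the form
\[
\vartheta/w^2=dt-\sqrt2\,df-d(1/w)
\]
is closed. By continuity $\vartheta\wedge d\vartheta=0$ everywhere, so $\ker\vartheta$ defines a $C^\infty$ foliation of codimension one.

The set $\partial X_k\times S^1$ is a compact leaf. Every other leaf lies over the interior of one half, and is the image of a map
\[
L_k\to\Int X_k\times S^1,\qquad
\tilde x\longmapsto\Bigl(x,\ \sqrt2\,\tilde f(\tilde x)+\frac1{w(x)}+t_0\Bigr).
\]
Here $x$ is the projection of $\tilde x$, the function $\tilde f\colon L_k\to\R$ lifts $f$, and $t_0$ is a constant. A nontrivial deck transformation changes $\tilde f$ by a nonzero integer. Since $\sqrt2$ is irrational, the map is an injective immersion. So the leaf is diffeomorphic to $L_k$.
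\end{proof}

\end{document}
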